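\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\no}[1]{\left\|#1\right\|}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tk}{\tilde k}
\newcommand{\tn}{\tilde n}
\newcommand{\tl}{\tilde l}

\begin{document}

\title[The periodic Zakharov--Kuznetsov equation]{Global Well-Posedness and Growth Bound for the Periodic Zakharov--Kuznetsov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zakharov--Kuznetsov equation on an arbitrary flat two-dimensional torus is shown to be globally well-posed in $H^s$ for every $s\geq1$. The data may be large, uniqueness holds in $L^\infty_tH^1$, and higher Sobolev norms grow at most like $\exp(Ct^4)$. The proof uses a differentiation by parts that gains one derivative outside a thin set of nearly resonant interactions. That set is controlled without loss by counting lattice points near the intersection of two conics.
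\end{abstract}

\maketitle

\section{Introduction and Results}

This article concerns real-valued solutions of the Zakharov--Kuznetsov (ZK) equation with periodic data,
\begin{subequations}\label{zk}
\begin{align}
&u_t+\partial_x\Delta u+\partial_x(u^2)=0,\qquad (x,y)\in\T^2,\ t\in\R,\\
&u(0)=u_0\in H^s(\T^2).
\end{align}
\end{subequations}
Here $\T^2$ is the quotient of $\R^2$ by an arbitrary lattice. The square torus $(\R/2\pi\mathbb Z)^2$ is the main example.

The ZK equation is a model for ion-acoustic waves in a magnetized plasma \cite{zk}; a rigorous derivation is given in \cite{lls}. It formally conserves the mass and the energy,
\begin{equation}\label{cons}
\mathcal M(u)=\int_{\T^2}u^2,\qquad \mathcal E(u)=\int_{\T^2}\Big(\tfrac12|\nabla u|^2-\tfrac13u^3\Big).
\end{equation}
Since $\no{u}_{L^3}^3\lesssim\no{u}_{L^2}^2\no{u}_{H^1}$, these two quantities control the $H^1$ norm for data of any size.

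On $\R^2$, Faminskii \cite{f} proved global well-posedness in $H^1$. The local theory was extended to $s>1/2$ by Gr\"unrock and Herr \cite{gh} and by Molinet and Pilod \cite{mp}, and to $s>-1/4$ by Kinoshita \cite{k}. On the cylinder $\R\times\T$, global well-posedness in $H^1$ was proved in \cite{mp}. For recent results on the cylinder at low regularity, and for growth bounds there, see Nowicki-Koth \cite{nk}.

Less is known in the fully periodic case. Linares, Panthee, Robert and Tzvetkov \cite{lprt} proved local well-posedness for $s>5/3$ and showed that the problem is not semilinear. Schippa \cite{s} reached $s>3/2$, and Kinoshita and Schippa \cite{ks} reached $s>1$. These results stop short of the space controlled by \eqref{cons}, so they cannot be iterated. To our knowledge, it has remained open whether smooth solutions on $\T^2$ exist for all time, and whether the problem is well-posed in the energy space. We answer both questions affirmatively.

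\vskip 3mm
\noindent\textbf{Notation.} The following conventions are used throughout.
\begin{itemize}
\item $A\lesssim B$ means $A\leq CB$, where $C$ may depend on the torus, and $A\sim B$ means $A\lesssim B\lesssim A$.
\item The torus carries its normalized measure, $\Gamma$ is the dual lattice, and $\widehat f(k)$, $k\in\Gamma$, are the Fourier coefficients of $f$. Using the scaling $u\mapsto c^2u(c^3t,cx,cy)$, we assume that $|k|\geq1$ for all $k\in\Gamma\setminus\{0\}$. The projection onto $|k|\leq M$ is denoted by $\Pi_M$.
\item For $k=(\xi_k,\eta_k)\in\R^2$ we put
\[
\omega(k)=\xi_k|k|^2,\qquad a_k=\sqrt3\,\xi_k+\eta_k,\qquad b_k=\sqrt3\,\xi_k-\eta_k,\qquad r_k=(a_k^2+b_k^2)^{1/2}\sim|k|.
\]
The coordinates $(a,b)$, used for ZK in \cite{gh}, give $6\sqrt3\,\omega(k)=a_k^3+b_k^3$. We call the lines $a=0$ and $b=0$ the \emph{axes}.
\item $N,K,A$ denote dyadic numbers $\geq1$. For a sequence $f$ on $\Gamma$, $[f]_K$ is its $\ell^2$ norm over $K/2\leq|k|<2K$.
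\item A \emph{solution} on a time interval $I$ is a real function $u\in L^\infty_{\rm loc}(I;H^1)$ that satisfies the equation in the sense of distributions. Its Fourier coefficients are locally Lipschitz in time, and $u$ is continuous in $L^2$ and weakly continuous in $H^1$.
\end{itemize}

\vskip 3mm
For comparison, we record the closest earlier result. It is not used in our proofs.

\begin{theorem}[Local well-posedness -- \cite{ks}]
On the square torus, problem \eqref{zk} is locally well-posed in $H^s$ for every $s>1$.
\end{theorem}

Our first result says that solutions of finite energy depend on their data in an almost Lipschitz way, when distances are measured in a weak norm.

\begin{theorem}[Stability]\label{t-stab}
Let $u,v$ be solutions on an interval $I\ni0$ whose norms in $L^\infty(I;H^1)$ are at most $R$, and let $d=\no{u(0)-v(0)}_{H^{-1/2}}$. If $d=0$, then $u=v$. If $d>0$, then
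\[
\no{u(t)-v(t)}_{H^{-1/2}}\leq C\,d\,\exp\Big(C|t|\log^{3/4}(e+1/d)\Big),\qquad t\in I,
\]
where $C$ depends only on $R$ and the torus.
\end{theorem}

The main result is the following.

\begin{theorem}[Global well-posedness and growth bound]\label{t-main}
Let $s\geq1$ and let $u_0\in H^s(\T^2)$ be real-valued. Then \eqref{zk} has a solution $u\in C(\R;H^s)$, which is unique in $L^\infty_{\rm loc}(\R;H^1)$ and conserves $\mathcal M$ and $\mathcal E$. For every $T>0$, the map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$. Moreover,
\begin{equation}\label{growth}
\no{u(t)}_{H^s}\leq C\big(1+\no{u_0}_{H^s}\big)^2\,e^{Ct^4},\qquad t\in\R,
\end{equation}
where $C$ depends only on $s$, $\no{u_0}_{H^1}$ and the torus. In particular, smooth data give global smooth solutions.
\end{theorem}

\begin{remark}
No arithmetic condition is imposed on the periods. We do not claim that the exponent $4$ in \eqref{growth} is optimal, and we prove nothing for $s<1$.
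\end{remark}

Our starting point is the scheme used by Isom, Mantzavinos and Stefanov \cite{ims} for the periodic derivative Schr\"odinger equation. They split off the resonant interactions, differentiate by parts to gain regularity, and turn this gain into a bound on the growth of Sobolev norms. Differentiation by parts goes back to Shatah \cite{sh} and was developed for periodic problems in \cite{bit,et}. We apply it to energy identities, as in the method of correction terms \cite{ckstt}.

In \cite{ims} the resonant terms are removed by a gauge transformation. For ZK they transfer energy between different frequencies, so they must be estimated instead. For example, on the square torus the frequencies $N(1,2)$, $N(3,-4)$, $N(-4,2)$ are exactly resonant. Waves of unit $H^1$ norm at these frequencies interact at a rate independent of $N$. Thus $H^1$ is critical for the resonant interactions, and a loss of $N^\varepsilon$ cannot be afforded.

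The main new ingredient is Proposition \ref{p-tri}. It bounds, with no loss, the interactions at frequency $N$ whose resonance function is $O(N)$. On the remaining interactions, differentiation by parts gains one derivative, which is exactly what the nonlinearity loses. Interactions near the axes need additional care. We weaken them by a suitable choice of the norm, and this is what allows arbitrary periods.

Proposition \ref{p-tri} is related to the Loomis--Whitney inequalities of \cite{ks}, but its proof is different. It combines the Cauchy--Schwarz argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{kst} with B\'ezout's theorem and an area argument in the manner of Jarn\'ik \cite{j}. Incidence counting has also been used to reach a global result for the cubic Schr\"odinger equation on $\T^2$, by Herr and Kwak \cite{hk}. The logarithms that remain are handled as in Brezis and Gallou\"et \cite{bg} and Yudovich \cite{y}. For continuity in $H^s$ we use slowly varying weights, following Koch and Tzvetkov \cite{kt}.

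\vskip 3mm
\noindent\textbf{Structure of the paper.} Section \ref{s-dbp} contains the energy identities and the differentiation by parts. The symbol bounds and the trilinear estimate are proved in Section \ref{s-apriori}. Theorem \ref{t-stab} is proved in Section \ref{s-stab}, and Theorem \ref{t-main} in Section \ref{s-main}.

\section{Splitting of Resonances and Differentiation by Parts}\label{s-dbp}

A \emph{triad} is a triple of nonzero elements of $\Gamma$ with $k_1+k_2+k_3=0$. Its resonance function $\Omega=\omega(k_1)+\omega(k_2)+\omega(k_3)$ satisfies
\begin{equation}\label{omega}
2\sqrt3\,\Omega=a_{k_1}a_{k_2}a_{k_3}+b_{k_1}b_{k_2}b_{k_3}.
\end{equation}
For a function $m$ on triads, we write
\[
\Lambda(m;u_1,u_2,u_3)=\sum_{\text{triads}}m(k_1,k_2,k_3)\,\widehat u_1(k_1)\widehat u_2(k_2)\widehat u_3(k_3).
\]

A \emph{weight} is a positive $C^1$ function $\Psi$ on $(0,\infty)$ with $|r\Psi'(r)|\leq\sigma\Psi(r)$ for some constant $\sigma$. Implicit constants may depend on $\sigma$. Note that $\Psi(r)\sim\Psi(r')$ when $r\sim r'$. We define
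\[
\no{f}_\Psi^2=\sum_{k\neq0}|k|^2\Psi(r_k)|\widehat f(k)|^2,\qquad h(k)=\omega(k)\Psi(r_k),\qquad h(0)=0.
\]
For $\Psi(r)=r^{2s-2}$, this seminorm is equivalent to that of $\dot H^s$. We use $r_k$ rather than $|k|$ so that $\partial_ah$ vanishes on $a=0$ and $\partial_bh$ vanishes on $b=0$.

Suppose that $U,w$ are real and $w_t+\partial_x\Delta w+\partial_x(Uw)=0$. Then $\partial_t\widehat w=i\omega\widehat w-i\xi\,\widehat{Uw}$. Since $h$ is odd, we find
\begin{equation}\label{en1}
\frac{d}{dt}\no{w}_\Psi^2=i\sum_{k_1+k_2+k_3=0}\big(h(k_2)+h(k_3)\big)\widehat U(k_1)\widehat w(k_2)\widehat w(k_3).
\end{equation}
If $U=w=u$, we can symmetrize. Triples containing a zero frequency then contribute nothing, and
\begin{equation}\label{en2}
\frac{d}{dt}\no{u}_\Psi^2=\frac{2i}{3}\,\Lambda\big(h(k_1)+h(k_2)+h(k_3);u,u,u\big).
\end{equation}

Now fix $\lambda\geq1$ and split a finitely supported symbol as $m=m^{\rm r}+m^{\rm nr}$, where $m^{\rm r}$ is the restriction of $m$ to the nearly resonant triads,
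\[
|\Omega|\leq\lambda\max_j|k_j|.
\]
Suppose that $\partial_tu_j+\partial_x\Delta u_j+\partial_xF_j=0$ for $j=1,2,3$. Differentiation by parts in the nonresonant term gives
\begin{equation}\label{dbp}
i\Lambda(m;u_1,u_2,u_3)=\frac{d}{dt}NF+i\Lambda(m^{\rm r};u_1,u_2,u_3)+i\sum_{j=1}^3\mathcal N_j,
\end{equation}
where
\[
NF=\Lambda\Big(\frac{m^{\rm nr}}{\Omega};u_1,u_2,u_3\Big),\qquad
\mathcal N_1=\Lambda\Big(\frac{\xi_{k_1}m^{\rm nr}}{\Omega};F_1,u_2,u_3\Big).
\]
The terms $\mathcal N_2,\mathcal N_3$ are defined in the same way, with $\xi_{k_j}$ in the symbol and $F_j$ in the $j$th slot.

\section{A Priori Estimates}\label{s-apriori}

For $K\leq N$, let $\cT_{N,K}$ be the set of triads $(k,n,l)$ such that
\[
|k|\geq|n|\geq|l|,\qquad N\leq|k|<2N,\qquad K\leq|l|<2K.
\]
Then $|n|\geq N/2$, and $|\Omega|\lesssim N^2K$ by \eqref{omega}. Every triad is a permutation of an element of some $\cT_{N,K}$. On $\cT_{N,K}$ we define
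\[
\kappa=\max\Big\{\frac{|\xi_k|}{|k|},\frac{|\xi_n|}{|n|},\frac{|\xi_l|}{|l|}\Big\},\qquad
\nu=\frac{\min\{|a_k|,|b_k|\}+K}{N},\qquad
\vartheta=\min\{\kappa,\nu^{1/2}\}+\frac{|\Omega|}{N^2K}.
\]
Since $\kappa\leq1$ and $K/N\leq\nu\lesssim1$, we have
\begin{equation}\label{kappa}
\kappa\,(K/N)^{1/2}\leq\vartheta .
\end{equation}

\begin{lemma}\label{l-symb}
For every weight $\Psi$, we have $|h(k)+h(n)|\lesssim\vartheta KN^2\Psi(N)$ on $\cT_{N,K}$.
\end{lemma}

\begin{proof}
If $|l|>|k|/4$, then $K\sim N$, and the claim follows from $|h(k)|+|h(n)|\lesssim\kappa N^3\Psi(N)$ and \eqref{kappa}.

Let $|l|\leq|k|/4$. We write $h(k)+h(n)=h(k)-h(k+l)$ and integrate $\nabla h$ along the segment from $k$ to $k+l$. On this segment $|\xi|\lesssim\kappa N$, and
\[
|\partial_\xi h|\lesssim N^2\Psi(N),\qquad|\partial_\eta h|\lesssim|\xi|N\Psi(N).
\]
This gives the bound $\kappa KN^2\Psi(N)$.

Next, assume by symmetry that $|a_k|\leq|b_k|$. In the coordinates $(a,b)$ we have $|a|\lesssim\nu N$ on the segment, and
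\[
|\partial_ah|\lesssim|a|N\Psi(N),\qquad|\partial_bh|\lesssim N^2\Psi(N).
\]
This gives the bound $(\nu K+|b_l|)N^2\Psi(N)$. Here $|b_k|\geq|k|$ and $|b_l|\leq2|l|\leq|k|/2$, so $|b_kb_n|\gtrsim N^2$. Hence \eqref{omega} yields $|b_l|\lesssim\nu^2K+|\Omega|/N^2$. The smaller of the two bounds is $O(\vartheta KN^2\Psi(N))$.
\end{proof}

The trilinear estimate is obtained by counting. For a finite set $\cR$ of triads, let
\[
D(\cR)=\max_{k,\,l'\in\Gamma}\#\big\{n:\ (k,n,-k-n)\in\cR\ \text{ and }\ (-n-l',n,l')\in\cR\big\}.
\]
Since $n$ is determined by $k$ and $l=-k-n$, we have the trivial bound
\begin{equation}\label{triv}
D(\cR)\lesssim K^2\qquad\text{for }\cR\subset\cT_{N,K}.
\end{equation}

\begin{lemma}\label{l-cs}
For nonnegative sequences $f_1,f_2,f_3$,
\[
\sum_{(k,n,l)\in\cR}f_1(k)f_2(n)f_3(l)\leq D(\cR)^{1/2}\prod_{j=1}^3\no{f_j}_{\ell^2}.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality in $n$, the square of the left side is at most
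\[
\no{f_2}_{\ell^2}^2\sum_n\ \sum_{(k,n,l),\,(k',n,l')\in\cR}f_1(k)f_3(l')\,f_1(k')f_3(l).
\]
The summand is at most $\frac12f_1(k)^2f_3(l')^2+\frac12f_1(k')^2f_3(l)^2$, and the two terms have the same sum. Each pair $(k,l')$ occurs at most $D(\cR)$ times.
\end{proof}

We will use three elementary facts.
\begin{itemize}
\item[(F1)] If $|g^{(j)}|\geq c>0$ on an interval, where $1\leq j\leq3$, then $\{|g|\leq\tau\}$ consists of $O(1)$ intervals of length $O((\tau/c)^{1/j})$.
\item[(F2)] Consider a graph of slope $O(1)$ over an interval of length $S$, in the coordinates $(\xi,\eta)$ or $(a,b)$. Its $W$-neighborhood contains $O((1+S)(1+W))$ points of $\Gamma$.
\item[(F3)] If the points of $\Gamma$ in a bounded convex set of area $\mathcal A$ are not collinear, then there are $O(1+\mathcal A)$ of them. This follows by triangulating their convex hull.
\end{itemize}

In the next two lemmas $L\geq N$. The small constant $\delta>0$ is chosen in the first lemma and is fixed afterwards.

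\begin{lemma}[Near the axes]\label{l-axis}
Let $K\leq A\leq\delta N$. Let $\cR$ be the set of triads in $\cT_{N,K}$ with $|\Omega|\leq L$ and $A\leq|a_k|+K<2A$. Then
\[
D(\cR)\lesssim(N/A)^{1/2}\,L/N .
\]
The same holds with $b_k$ in place of $a_k$.
\end{lemma}

\begin{proof}
If $L\geq\delta N^2K$, the claim follows from \eqref{triv}. Assume that $L<\delta N^2K$. For small $\delta$, every triad in $\cR$ has $|a_k|,|a_n|\lesssim A$ and $|b_k|\sim|b_n|\sim N$. By \eqref{omega}, $|b_l|\lesssim\delta K$, and therefore $|a_l|\sim K$.

Fix $k$ and $l'$, with coordinates $(a_k,b_k)=(a,b)$ and $(a_{l'},b_{l'})=(a',b')$. The coordinates $(p,q)=(a_n,b_n)$ of a point counted in $D(\cR)$ satisfy $|p+a|,|q+b|\leq4K$ and
\begin{equation}\label{two}
|ap(p+a)+bq(q+b)|\lesssim L,\qquad|a'p(p+a')+b'q(q+b')|\lesssim L.
\end{equation}
For $|p+a|\leq4K$, let $\gamma(p)$ be the root near $-b$ of $b\gamma(\gamma+b)=-ap(p+a)$. Then $|\gamma+b|\lesssim K$, and
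\[
\gamma'=-\frac{a(2p+a)}{b(2\gamma+b)}=O\Big(\frac{A^2}{N^2}\Big),\qquad
\gamma''=-\frac{2a+2b(\gamma')^2}{b(2\gamma+b)}=O\Big(\frac{A}{N^2}\Big).
\]
The first inequality in \eqref{two} gives $|q-\gamma(p)|\lesssim L/N^2$. The second then gives $|g(p)|\lesssim L$, where
\[
g(p)=a'p(p+a')+b'\gamma(p)(\gamma(p)+b').
\]
We compute
\[
g'=a'(2p+a')+O(KA^2/N),\qquad g''=2a'+O(KA/N).
\]
Thus $|g''|\sim K$ if $\delta$ is small. If in addition $A\geq C_1K$ with $C_1$ large, then $|g'|\sim KA$.

By (F1), $p$ lies in $O(1)$ intervals of length $S\lesssim K$. For $A<C_1K$ we have $S\lesssim(L/K)^{1/2}$, and for $A\geq C_1K$ we have $S\lesssim\min\{K,L/(KA)\}$. In both cases $S\lesssim(L/A)^{1/2}$. By (F2), the number of points $n$ is
\[
\lesssim(1+S)(1+L/N^2)\lesssim1+(L/A)^{1/2}+KL/N^2\lesssim(N/A)^{1/2}L/N .
\]
The argument is symmetric in $a$ and $b$.
\end{proof}

\begin{lemma}[Away from the axes]\label{l-away}
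Let $\rho\in\{1,\frac12,\frac14,\dots\}$. Let $\cR$ be the set of triads in $\cT_{N,K}$ with $|\Omega|\leq L$, $\nu>\delta$ and $\rho/2<\kappa\leq\rho$. Then $\cR$ is a union of $O(1)$ sets $\cR'$, each of which satisfies
\begin{equation}\label{away}
D(\cR')\lesssim\frac{L}{\rho N}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Rescaling.} For $z=(z_1,z_2)$, put $|z|_\rho=(\rho^2z_1^2+z_2^2)^{1/2}$ and $\omega_\rho(z)=z_1|z|_\rho^2$, so that
\[
\nabla\omega_\rho(z)=(z_2^2+3\rho^2z_1^2,\ 2z_1z_2).
\]
Let $\varepsilon=K/N$ and $\tau=L/(\rho N^2K)$. To a triad in $\cR$ we associate
\[
\tk=\Big(\frac{\xi_k}{\rho N},\frac{\eta_k}{N}\Big),\qquad
\tn=\Big(\frac{\xi_n}{\rho N},\frac{\eta_n}{N}\Big),\qquad
\tl=\Big(\frac{\xi_l}{\rho K},\frac{\eta_l}{K}\Big).
\]
Then $\tn=-\tk-\varepsilon\tl$, and
\begin{equation}\label{Z}
\begin{gathered}
\tfrac12\leq|\tk|_\rho,|\tn|_\rho,|\tl|_\rho\leq2,\qquad
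\tfrac14\leq\max\{|\tk_1|,|\tn_1|,|\tl_1|\}\leq2,\\
\varepsilon+\min_\pm|\sqrt3\rho\tk_1\pm\tk_2|\geq\delta .
\end{gathered}
\end{equation}
Let $\mathcal Z$ be the set of all parameters $(\varepsilon,\rho,\tk,\tl)\in[0,1]^2\times\R^4$ that satisfy \eqref{Z} with $\tn=-\tk-\varepsilon\tl$. It is compact and does not depend on $N,K,L$. Consider the quadratic polynomials
\[
F(z)=\tk\cdot\nabla\omega_\rho(z)+z\cdot\nabla\omega_\rho(\tk),\qquad
G(z)=\tl\cdot\nabla\omega_\rho(z)+\varepsilon z\cdot\nabla\omega_\rho(\tl).
\]
Since $\omega_\rho$ is a cubic form,
\[
F(z)=\omega_\rho(\tk+z)-\omega_\rho(\tk)-\omega_\rho(z),\qquad
\varepsilon G(z)=\omega_\rho(\varepsilon\tl+z)-\omega_\rho(\varepsilon\tl)-\omega_\rho(z).
\]
Hence $F(\tn)=\varepsilon G(\tn)$. For parameters coming from a triad, this common value is $-\Omega/(\rho N^3)$.

By compactness, it suffices to prove the following. Every $P^0=(\varepsilon^0,\rho^0,\tk^0,\tl^0)\in\mathcal Z$ has a neighborhood such that the triads of $\cR$ with parameters in this neighborhood form a set $\cR'$ satisfying \eqref{away}. Constants may now depend on $P^0$, and a superscript $0$ refers to $P^0$.

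Fix $k$ and $l'$. Form $F$ from $k$ and $G$ from $l'$. Every $n$ counted in $D(\cR')$ satisfies
\begin{equation}\label{FG}
|F(\tn)|\leq\varepsilon\tau,\qquad|G(\tn)|\leq\tau .
\end{equation}
By shrinking the neighborhood, we can make $F,G,\tn$ as close as we wish to $F^0,G^0,\tn^0$. If $\tau\gtrsim1$, then $K^2\leq NK\lesssim L/(\rho N)$, and \eqref{triv} suffices. So we may assume that $\tau$ is small. We may also assume that $G^0(\tn^0)=0$, since otherwise \eqref{FG} has no solutions. Then $F^0(\tn^0)=0$ as well.

\smallskip
\emph{Step 2: The case $\varepsilon^0=0$.} Write $\tk^0=(\xi,\eta)$ and $\varrho=\rho^0$. We have $\tn^0=-\tk^0$ and $\nabla F^0(\tn^0)=-\nabla\omega_\varrho(\tk^0)$, whose first component is nonzero. The condition $G^0(\tn^0)=0$ says that $\tl^0$ is orthogonal to this vector. So $\tl^0$ is tangent to the curve $F^0=0$ at $\tn^0$, and
\[
\tl^0=t\,(-2\xi\eta,\ \eta^2+3\varrho^2\xi^2),\qquad t\neq0 .
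\]
The second condition in \eqref{Z} forces $\xi\neq0$, and the third gives $3\varrho^2\xi^2\neq\eta^2$. A direct computation yields
\[
\tl^0\cdot\nabla G^0(\tn^0)=-2\,\tk^0\cdot\nabla\omega_\varrho(\tl^0)=-6t^2\,\omega_\varrho(\tk^0)\,(3\varrho^2\xi^2-\eta^2)\neq0 .
\]
By the implicit function theorem, the curve $F=0$ is, near $\tn^0$, a graph $z_1=\gamma(z_2)$ with $|\gamma'|\lesssim1$. The derivative of $G(\gamma(z_2),z_2)$ is bounded away from zero there.

Now \eqref{FG} gives $|\tn_1-\gamma(\tn_2)|\lesssim\varepsilon\tau$ and confines $\tn_2$ to an interval of length $O(\tau)$. We also know that $|\tn+\tk|\lesssim\varepsilon$. In the original variables, $\eta_n$ lies in an interval of length $S\lesssim\min\{K,N\tau\}$, and $n$ lies within $O(\rho N\varepsilon\tau)=O(L/N^2)$ of a graph of slope $O(1)$. By (F2), the number of points $n$ is
\[
\lesssim1+N\tau+KL/N^2\lesssim L/(\rho N).
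\]

\smallskip
\emph{Step 3: The case $\varepsilon^0>0$; the two conics.} Here $K\sim N$. Put $\varrho=\rho^0$ and
\[
k_1=\tk^0,\qquad k_2=\varepsilon^0\tl^0,\qquad k_3=\tn^0,\qquad k_j=(\xi_j,\eta_j).
\]
Then $\sum k_j=0$ and $\sum\omega_\varrho(k_j)=0$. Also $|k_j|_\varrho\neq0$ for each $j$, and the $\xi_j$ are not all zero. We make three observations.

(a) \emph{The vectors $k_1,k_2$ are linearly independent.} Otherwise $k_j=t_je$ with $t_j\neq0$, and $0=\sum\omega_\varrho(k_j)=3t_1t_2t_3\,\omega_\varrho(e)$. This forces $\xi_j=0$ for all $j$.

(b) \emph{The polynomials $F^0,G^0$ have no common factor over $\mathbb C$.} By (a), their quadratic parts span the same two-dimensional space as $z_2^2+3\varrho^2z_1^2$ and $z_1z_2$. So they have degree two and are not proportional. The leading part of a common linear factor must divide both of these forms. This is possible only if $\varrho=0$ and the factor is a multiple of $z_2-c$. In that case $\eta_j\neq0$, and $F^0$, $\varepsilon^0G^0$ are the polynomials
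\[
z_1\eta_j(\eta_j+2z_2)+\xi_jz_2(z_2+2\eta_j),\qquad j=1,2.
\]
Such a polynomial vanishes on $z_2=c$ only if $c=-\eta_j/2$ and $\xi_j=0$. Hence all $\xi_j$ vanish, a contradiction.

(c) \emph{At least one of $\nabla F^0(k_3)$, $\nabla G^0(k_3)$ is nonzero.} Otherwise $\nabla\omega_\varrho(k_j)$ is the same for $j=1,2,3$. So is $(\eta_j\pm\sqrt3\varrho\xi_j)^2$, for each choice of sign. Three real numbers with equal squares and zero sum must vanish. Hence $|k_j|_\varrho=0$, a contradiction.

\smallskip
\emph{Step 4: The case $\varepsilon^0>0$; the count.} Both conics pass through the origin, and $k_3\neq0$. By (b) and B\'ezout's theorem, their intersection multiplicity at $k_3$ is at most $3$. By (c), one of them is a smooth graph near $k_3$. Along this graph, the other polynomial has a nonzero derivative of some order $j\in\{1,2,3\}$ at $k_3$. These properties persist, with uniform bounds, for $F,G$ close to $F^0,G^0$.

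By \eqref{FG} and (F1), the points $\tn$ lie within $O(\tau)$ of $O(1)$ arcs of length $O(\tau^{1/3})$ and bounded curvature. They are therefore covered by $O(1)$ rectangles of dimensions $O(\tau^{1/3})\times O(\tau^{2/3})$. In the original variables, these become parallelograms of area
\[
O(\rho N^2\tau)=O(L/N).
\]
By (F3), each contains $O(L/N)$ of the points $n$, unless these points are collinear.

It remains to count the points on a line. By (b), $F^0$ and $G^0$ do not both vanish identically on any line through $k_3$. By compactness, on every line passing close to $k_3$, one of $F,G$ restricts to a polynomial of degree at most two in the arclength with some coefficient of size $\gtrsim1$. Hence \eqref{FG} confines $\tn$ to $O(1)$ segments of length $O(\tau^{1/2})$. Distinct points $\tn$ are at least $1/N$ apart, so their number is
\[
\lesssim1+N\tau^{1/2}\lesssim1+\big(L/(\rho N)\big)^{1/2}\lesssim L/(\rho N).
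\]
This proves \eqref{away}.
\end{proof}

\begin{proposition}\label{p-tri}
For $K\leq N\leq L$ and nonnegative sequences $f_1,f_2,f_3$,
\[
\sum_{\cT_{N,K},\ |\Omega|\leq L}\vartheta\,f_1(k)f_2(n)f_3(l)\lesssim\Big(\frac LN\Big)^{1/2}[f_1]_N[f_2]_N[f_3]_K .
\]
\end{proposition}

\begin{proof}
Normalize the three norms on the right to be $1$, and apply Lemma \ref{l-cs} to each of the pieces below. Since $|\Omega|\lesssim N^2K$, we have $|\Omega|/(N^2K)\lesssim(L/(N^2K))^{1/2}$. By \eqref{triv}, this part of $\vartheta$ contributes
\[
\lesssim\big(L/(N^2K)\big)^{1/2}K\leq(L/N)^{1/2}.
\]
Now consider the part $\min\{\kappa,\nu^{1/2}\}$. By Lemma \ref{l-axis}, the triads with $\nu\leq\delta$ contribute
\[
\lesssim\sum_{A\leq N}(A/N)^{1/2}(N/A)^{1/4}(L/N)^{1/2}\lesssim(L/N)^{1/2}.
\]
By Lemma \ref{l-away}, those with $\nu>\delta$ contribute $\lesssim\sum_\rho\rho\,(L/(\rho N))^{1/2}\lesssim(L/N)^{1/2}$.
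\end{proof}

\begin{corollary}\label{c-tri}
For $\lambda\geq1$ and nonnegative sequences $f_1,f_2,f_3$,
\begin{align}
\sum_{\cT_{N,K},\ |\Omega|\leq\lambda|k|}\vartheta\,f_1(k)f_2(n)f_3(l)&\lesssim\lambda^{1/2}\,[f_1]_N[f_2]_N[f_3]_K,\label{res}\\
\sum_{\cT_{N,K},\ |\Omega|>\lambda|k|}\frac{\vartheta}{|\Omega|}\,f_1(k)f_2(n)f_3(l)&\lesssim\lambda^{-1/2}N^{-1}\,[f_1]_N[f_2]_N[f_3]_K.\label{nonres}
\end{align}
\end{corollary}

\begin{proof}
For \eqref{res}, take $L=2\lambda N$. For \eqref{nonres}, decompose into the regions $L/2<|\Omega|\leq L$ with $L=2^j\lambda N$, $j\geq1$, and sum $L^{-1}(L/N)^{1/2}$.
\end{proof}

Finally, we need two product estimates.

\begin{lemma}\label{l-prod}
Let $M\geq e$ and $f,g\in H^1$. Then
\[
\no{\Pi_M(f^2)}_{H^1}\lesssim(\log M)^{1/2}\no{f}_{H^1}^2,\qquad
\no{\Pi_M(fg)}_{H^{-1/2}}\lesssim(\log M)^{1/2}\no{f}_{H^1}\no{g}_{H^{-1/2}} .
\]
\end{lemma}

\begin{proof}
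By the Cauchy--Schwarz inequality,
\begin{equation}\label{l1}
\sum_{|k|\leq M}|\widehat f(k)|\lesssim(\log M)^{1/2}\no{f}_{H^1}.
\end{equation}
In $f^2$, the terms in which the smaller frequency is at most $M$ are bounded by \eqref{l1} and Young's inequality. The other terms contribute $O(M^{-2}\no{f}_{H^1}^2)$ to each of the $O(M^2)$ Fourier coefficients with $|k|\leq M$. Their $H^1$ norm is therefore $O(\no{f}_{H^1}^2)$.

By duality, the second estimate follows from
\[
\no{f\psi}_{H^{1/2}}\lesssim(\log M)^{1/2}\no{f}_{H^1}\no{\psi}_{H^{1/2}}\qquad\text{for }\psi=\Pi_M\psi.
\]
To prove this, replace all Fourier coefficients by their absolute values and put the half derivative on the factor of larger frequency. If that factor is $\psi$, use \eqref{l1}. If it is $f$, use H\"older's inequality and the embedding $H^{1/2}\subset L^4$.
\end{proof}

\section{Stability: Proof of Theorem \ref{t-stab}}\label{s-stab}

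We may assume that $R\geq1$. Put $w=u-v$ and $U=u+v$, so that
\[
w_t+\partial_x\Delta w+\partial_x(Uw)=0,\qquad U_t+\partial_x\Delta U+\partial_x(u^2+v^2)=0 .
\]
Take $\Psi(r)=r^{-3}$, for which $|h(k)|\lesssim|\xi_k|/|k|\leq1$, and let
\[
Y(t)=|\widehat w(0)|^2+\no{w(t)}_\Psi^2\sim\no{w(t)}_{H^{-1/2}}^2 .
\]
The mean $\widehat w(0)$ is constant in time. Since $h$ is bounded and $w,Uw\in L^\infty_tL^2$, termwise differentiation is justified. Thus $Y$ is Lipschitz, and $Y'$ is given almost everywhere by \eqref{en1}.

Fix $M\geq e$ and write $\ell=(\log M)^{1/2}$. In \eqref{en1}, the terms with $k_1=0$ vanish. Those with $k_2=0$ or $k_3=0$ contribute
\[
\lesssim|\widehat w(0)|\no{U}_{H^{1/2}}\no{w}_{H^{-1/2}}\lesssim RY.
\]
The triads with some $|k_j|>M$ contribute $O(R^3/M)$. This follows from Young's inequality, with the factor of largest frequency in $\ell^2$ and the other two in $\ell^{4/3}$, because $\|\widehat f\|_{\ell^{4/3}}\lesssim\no{f}_{H^1}$. Hence
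\begin{equation}\label{Y}
Y'=i\Lambda(m;U,w,w)+O(RY+R^3/M),
\end{equation}
where $m$ is the restriction of $h(k_2)+h(k_3)$ to the triads with all $|k_j|\leq M$.

We claim that, when $(k_1,k_2,k_3)$ is a permutation of $(k,n,l)\in\cT_{N,K}$,
\begin{equation}\label{mdiff}
|m|\lesssim\vartheta\,|k_1|\,|k_2|^{-1/2}|k_3|^{-1/2}.
\end{equation}
If $k_1$ takes the place of $l$, the right side is $\sim\vartheta K/N$, and this is Lemma \ref{l-symb}. Otherwise the right side is $\sim\vartheta(N/K)^{1/2}$. In that case $|m|\lesssim\kappa$, and \eqref{kappa} applies.

For sequences supported in $|k|\leq M$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{sums}
\begin{aligned}
\sum_{K\leq N}[f_1]_N[f_2]_N[f_3]_K&\lesssim\ell\prod_j\no{f_j}_{\ell^2},\\
\sum_{K\leq N}N^{-1}[f_1]_N[f_2]_N[f_3]_K&\lesssim\prod_j\no{f_j}_{\ell^2},
\end{aligned}
\end{equation}
where both $K$ and $N$ are summed. We now apply \eqref{dbp} with $F_1=u^2+v^2$ and $F_2=F_3=Uw$. Use \eqref{mdiff}, Corollary \ref{c-tri} and \eqref{sums} with the sequences $|k||\widehat U|$, $|k|^{-1/2}|\widehat w|$, $|k|^{-1/2}|\widehat w|$, in every order. This gives
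\[
|\Lambda(m^{\rm r};U,w,w)|\lesssim\lambda^{1/2}\ell RY,\qquad|NF|\lesssim\lambda^{-1/2}RY .
\]
In $\mathcal N_j$, the extra factor $|\xi_{k_j}|\lesssim N$ is cancelled by the factor $N^{-1}$ in \eqref{nonres}. By Lemma \ref{l-prod},
\[
\sum_j|\mathcal N_j|\lesssim\lambda^{-1/2}\ell\Big(\no{\Pi_MF_1}_{H^1}Y+R\,Y^{1/2}\no{\Pi_MF_2}_{H^{-1/2}}\Big)\lesssim\lambda^{-1/2}\ell^2R^2Y .
\]

Choose $\lambda=C_2R^2\ell$, with $C_2$ so large that $|NF|\leq Y/2$. Then $Z=Y-\operatorname{Re}NF$ is comparable to $Y$. By \eqref{Y} and \eqref{dbp},
\[
|Z'|\leq C\big(\ell^{3/2}Z+M^{-1}\big),\qquad C=C(R).
\]
Gronwall's inequality yields, for every $M\geq e$,
\[
\no{w(t)}_{H^{-1/2}}^2\leq C\big(d^2+M^{-1}\big)\exp\big(C|t|\log^{3/4}M\big).
\]
If $d>0$, take $M=e+d^{-2}$. If $d=0$, let $M\to\infty$; the right side tends to zero because $3/4<1$. \qed

\section{Global Well-Posedness and Growth Bound: Proof of Theorem \ref{t-main}}\label{s-main}

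Let $u^M=\Pi_Mu^M$ solve the Galerkin system
\[
u^M_t+\partial_x\Delta u^M+\partial_x\Pi_M\big((u^M)^2\big)=0,\qquad u^M(0)=\Pi_Mu_0 .
\]
This finite-dimensional system conserves $\mathcal M$ and $\mathcal E$. Hence $u^M$ is global, and
\begin{equation}\label{H1}
\sup_{M,\,t}\no{u^M(t)}_{H^1}\leq R,
\end{equation}
where $R\geq1$ depends only on an upper bound for $\no{u_0}_{H^1}$. Define
\[
\beta(f)=|\widehat f(0)|+\sum_KK[\widehat f\,]_K,\qquad\text{so that}\qquad\|\widehat f\|_{\ell^1}+\no{f}_{H^1}\lesssim\beta(f).
\]

\begin{proposition}\label{p-growth}
Let $\Psi$ be a nondecreasing weight and let $B\geq1$. If $\beta(u^M(t))\leq B$ for $|t|\leq T$, then
\[
\no{u^M(t)}_\Psi\leq2\no{u_0}_\Psi\exp\big(CB^{3/2}T\big),\qquad|t|\leq T,
\]
where $C$ depends only on $R$, $\sigma$ and the torus.
\end{proposition}

\begin{proof}
Write $u=u^M$ and $\phi_N=N^2\Psi(N)$. Identity \eqref{en2} holds for the Galerkin system, and the sum in it is finite. Let $m=h(k_1)+h(k_2)+h(k_3)$, restricted to the triads with all $|k_j|\leq M$. Since $\Psi$ is nondecreasing, $|h(l)|\lesssim\kappa(K/N)^2K\phi_N$ on $\cT_{N,K}$. Together with Lemma \ref{l-symb} and \eqref{kappa}, this gives
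\[
|m|\lesssim\vartheta K\phi_N\qquad\text{on }\cT_{N,K}.
\]
Apply \eqref{dbp} with $F_j=\Pi_M(u^2)$. By Corollary \ref{c-tri},
\begin{align*}
|\Lambda(m^{\rm r};u,u,u)|&\lesssim\lambda^{1/2}\sum_{K\leq N}K[\widehat u]_K\,\phi_N[\widehat u]_N^2\lesssim\lambda^{1/2}B\no{u}_\Psi^2,\\
|NF|&\lesssim\lambda^{-1/2}\sum_{K\leq N}\frac KN[\widehat u]_K\,\phi_N[\widehat u]_N^2\lesssim\lambda^{-1/2}R\no{u}_\Psi^2 .
\end{align*}
In $\mathcal N_j$, the extra factor $\xi_{k_j}$ is $O(K)$ if $F_j$ carries the smallest frequency, and $O(N)$ otherwise. Therefore
\[
\sum_j|\mathcal N_j|\lesssim\lambda^{-1/2}\Big(\no{u^2}_{H^1}\no{u}_\Psi^2+B\no{u^2}_\Psi\no{u}_\Psi\Big).
\]
Putting the weight on the factor of larger frequency and using Young's inequality, we obtain
\[
\no{u^2}_\Psi\lesssim B\no{u}_\Psi,\qquad\no{u^2}_{H^1}\lesssim B^2.
\]
Thus $\sum_j|\mathcal N_j|\lesssim\lambda^{-1/2}B^2\no{u}_\Psi^2$.

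Choose $\lambda=C_3R^2B$, with $C_3$ so large that $|NF|\leq\frac12\no{u}_\Psi^2$. Then $Z=\no{u}_\Psi^2-\frac23\operatorname{Re}NF$ lies between $\frac23\no{u}_\Psi^2$ and $\frac43\no{u}_\Psi^2$, and it satisfies $|Z'|\leq CB^{3/2}Z$. Gronwall's inequality completes the proof.
\end{proof}

We now prove Theorem \ref{t-main} in four steps.

\smallskip
\noindent\emph{Step 1: Existence and uniqueness.} By \eqref{H1}, $u^M$ is bounded in $L^\infty_tH^1$ and $u^M_t$ is bounded in $L^\infty_tH^{-2}$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges in $C([-T,T];H^{s'})$ for all $T>0$ and $s'<1$. The limit $u$ is a global solution with $u(0)=u_0$ and $\no{u(t)}_{H^1}\leq R$. It conserves $\mathcal M$, and weak lower semicontinuity gives $\mathcal E(u(t))\leq\mathcal E(u_0)$. Uniqueness follows from Theorem \ref{t-stab}.

Apply the same construction to the datum $u(t_0)$. By uniqueness, it produces $u(t_0+\cdot)$, and evaluating at time $-t_0$ gives $\mathcal E(u_0)\leq\mathcal E(u(t_0))$. Hence $\mathcal E$ is conserved.

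\smallskip
\noindent\emph{Step 2: Continuity in $H^1$.} Let $u_{0,j}\to u_0$ in $H^1$ and $t_j\to t$, and let $u_j$ be the corresponding solutions. They are uniformly bounded in $H^1$. By Theorem \ref{t-stab} and interpolation, $u_j(t_j)\to u(t)$ in $L^2\cap L^3$ and weakly in $H^1$. Also,
\[
\mathcal E(u_j(t_j))=\mathcal E(u_{0,j})\to\mathcal E(u_0)=\mathcal E(u(t)).
\]
So the $H^1$ norms converge, and $u_j(t_j)\to u(t)$ strongly in $H^1$. Taking $u_{0,j}=u_0$ shows that $u\in C(\R;H^1)$. The general case then gives $u_j\to u$ in $C([-T,T];H^1)$. This proves the theorem for $s=1$, where \eqref{growth} follows from \eqref{H1}.

\smallskip
\noindent\emph{Step 3: The growth bound.} Let $s>1$ and
\[
\Theta=e+\sup_{|t|\leq T}\no{u^M(t)}_{H^s},
\]
which is finite. Split the sum defining $\beta$ at $K=\Theta^{1/(s-1)}$, and use the $H^1$ norm below this point and the $H^s$ norm above it. This gives
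\begin{equation}\label{beta}
\beta(u^M(t))\leq C(\log\Theta)^{1/2},\qquad|t|\leq T,
\end{equation}
with $C=C(s,R)$. Proposition \ref{p-growth} with $\Psi(r)=r^{2s-2}$, together with conservation of the mean, yields
\[
\log\Theta\leq\log\big(1+\no{u_0}_{H^s}\big)+C+CT(\log\Theta)^{3/4}.
\]
The last term is at most $\frac12\log\Theta+CT^4$. Hence
\[
\Theta\leq C\big(1+\no{u_0}_{H^s}\big)^2e^{CT^4},
\]
uniformly in $M$. Letting $M\to\infty$ proves \eqref{growth}.

\smallskip
\noindent\emph{Step 4: Continuity in $H^s$.} Let $s>1$ and $u_{0,j}\to u_0$ in $H^s$. These data form a compact subset of $H^s$. So there are numbers $q_i\geq1$, with $q_{i+1}\geq2q_i$, such that each datum $f$ among them satisfies
\[
\sum_{r_k>q_i}|k|^{2s}|\widehat f(k)|^2\leq2^{-i},\qquad i\geq1.
\]
Let $\chi$ be smooth and nondecreasing, with $\chi(r)=0$ for $r\leq1$ and $\chi(r)=1$ for $r\geq2$. Then
\[
\Psi(r)=r^{2s-2}\Big(1+\sum_{i\geq1}\chi(r/q_i)\Big)
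\]
is a nondecreasing weight. The data are bounded in $\no{\cdot}_\Psi$, and $\Psi(r)/r^{2s-2}\to\infty$ as $r\to\infty$.

By Step 3 and \eqref{beta}, $\beta$ is uniformly bounded on $[-T,T]$ along the Galerkin approximations of all these solutions. Proposition \ref{p-growth} and a passage to the limit then bound $\no{u_j(t)}_\Psi$ and $\no{u(t)}_\Psi$ uniformly in $j$ and $|t|\leq T$. Consequently,
\[
\lim_{M\to\infty}\ \sup_j\ \sup_{|t|\leq T}\Big(\no{(1-\Pi_M)u_j(t)}_{H^s}+\no{(1-\Pi_M)u(t)}_{H^s}\Big)=0 .
\]
Combined with Step 2, this shows that $u\in C(\R;H^s)$ and that $u_j\to u$ in $C([-T,T];H^s)$. \qed

\end{document}
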